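\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\length}{{\rm length}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Geodesic nets on Riemannian manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C22; Secondary 53C23, 52C25}

\begin{abstract}
We prove that every complete Riemannian manifold of finite volume and dimension $n\geq 2$ contains a stationary geodesic net. No assumption is made on the ends. In fact, it contains a sequence of nets which becomes equidistributed, and every invariant probability measure of the geodesic flow is, up to orientation, a limit of nets. Even on closed manifolds, density and equidistribution were known only for generic metrics. When $n\geq 3$, the nets can be taken of multiplicity one, and their number grows at least exponentially with the length.
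\end{abstract}

\maketitle

\section{Introduction}

A (stationary) {\it geodesic net} in a Riemannian manifold~$M$ is a finite graph mapped to~$M$, whose edges are nonconstant geodesic segments with positive integer multiplicities, such that at every vertex the outgoing unit tangent vectors, counted with multiplicity, add up to zero. The net has {\it multiplicity one} if all the multiplicities equal~$1$ and no arc of~$M$ is covered twice. It is then an embedded graph, once its crossings are declared to be vertices. All our manifolds are smooth, connected, without boundary and of dimension $n\geq 2$.

Geodesic nets are the critical objects associated with sweepouts by graphs. Nabutovsky, Rotman and Sabourau~\cite{NRS} proved that a closed manifold can be swept out by graphs of length at most $c_n\vol(M)^{1/n}$, and Nabutovsky and Rotman~\cite{NR} had found a net satisfying a bound of the same form. Sweepouts have two limitations as a source of nets. On a noncompact manifold, a min-max sequence may escape to infinity. On a closed manifold, different sweepouts may produce multiples of the same net. Both difficulties have been overcome under additional assumptions.

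\medskip

\noindent {\bf Noncompact manifolds.}
Complete surfaces of finite area contain closed geodesics, by the work of Thorbergsson~\cite{T} and Bangert~\cite{B}. The corresponding question in higher dimension goes back to Bangert; see~\cite{BM}. For nets, Chambers, Liokumovich, Nabutovsky and Rotman~\cite{CLNR} answered it when the ends of~$M$ are locally convex. Beach~\cite{Be} studied the length of the shortest geodesic flower (a net with one vertex) in the same setting.

\medskip

\noindent {\bf Generic metrics.}
Liokumovich and Staffa~\cite{LS} proved that geodesic nets are dense in a closed manifold with a Baire-generic metric. Generic equidistribution is due to Li and Staffa~\cite{LiS} for $n\leq 3$ and to Staffa~\cite{S} in general, through the Weyl law for $1$-cycles. For an arbitrary metric on an arbitrary closed manifold, it was not known, to our knowledge, whether there are infinitely many nets, or whether there is a single net which is not a union of closed geodesics. See~\cite{NP} for a survey, and~\cite{O} for the infinitude of closed geodesics on spheres and $3$-manifolds.

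\subsection{Existence and density}

Our first theorem removes both the assumption on the ends and the assumption of genericity.

\begin{theorem} \label{theo:A}
Let $M$ be a complete Riemannian $n$-manifold of finite volume. Then $M$ contains infinitely many connected geodesic nets, none of which is a union of closed geodesics, and whose union is dense in~$M$. If $n\geq 3$, they can be taken of multiplicity one.
\end{theorem}

\subsection{Equidistribution and counting}

Denote by $SM$ the unit tangent bundle of~$M$ and by~$\varphi^t$ the geodesic flow. The next result is a closing lemma for nets in which the metric is not perturbed.

\begin{theorem} \label{theo:B}
Let $M$ be a complete Riemannian $n$-manifold of finite volume, and let $\mu$ be a $\varphi^t$-invariant probability measure on~$SM$. There exist connected geodesic nets~$N_j$, of multiplicity one if $n\geq 3$, such that
\[
\frac{1}{\length(N_j)}\int_{N_j} f(\dot\gamma)\,ds \longrightarrow \int_{SM} f\,d\mu
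\]
for every bounded continuous function~$f$ on~$SM$ with $f(-v)=f(v)$. In particular, for the Liouville measure, the nets~$N_j$ become equidistributed in~$M$, both in position and in direction.
\end{theorem}

\begin{theorem} \label{theo:C}
Let $M$ be a complete Riemannian manifold of finite volume and dimension $n\geq 3$. There exists $c>0$ such that, for all large~$T$, there are at least $e^{cT}$ connected geodesic nets of multiplicity one and length at most~$T$ with pairwise distinct images.
\end{theorem}

\begin{remark}
The finiteness of the volume is used only through the following consequence of Poincar\'e's recurrence theorem:
\begin{equation} \label{eq:rec}
\parbox{0.8\linewidth}{for every nonempty open set $O\subseteq SM$, there are arbitrarily large~$t$ such that $\varphi^t(O)\cap O\neq\emptyset$.}
\end{equation}
Except for the assertion about the Liouville measure, the three theorems hold for every complete manifold satisfying~\eqref{eq:rec}. Some assumption is needed, since a strictly convex function rules out nets. We do not obtain closed geodesics, nor a bound on the length of the nets in terms of the volume.
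\end{remark}

\subsection{Outline of the proof}

We do not use min-max theory. We first allow real positive weights on the edges, and deduce from~\eqref{eq:rec} that every finite system of forces which annihilates the Killing fields can be balanced by geodesic segments under tension. The duality behind this step is that of Roth and Whiteley~\cite{RW} for tensegrity frameworks.

To pass to rational weights, we need a critical point of the weighted length which is nondegenerate modulo isometries. For this, we observe that merging two vertices located at the same point does not change the forces on the other vertices, but adds a positive semidefinite form to the second variation. We show that the common kernel of these forms consists of Killing fields. The use of semidefinite stress forms is inspired by Connelly~\cite{C}. Finally, we remove the multiplicities by replacing each vertex with a cloud of points and each edge with a quasi-random bipartite graph.

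\section{Weighted geodesic graphs} \label{sec:graphs}

In this section, we fix the terminology and prove two elementary lemmas. From now on, $M$ is complete and satisfies~\eqref{eq:rec}. We denote by~$\g$ the space of Killing fields of~$M$. For a finite family~$A$ of points, we let $T_A=\bigoplus_{a\in A}T_aM$, and we denote by $\g|_A$ the image of~$\g$ in~$T_A$.

\begin{definition}
A geodesic segment is \emph{admissible} if its endpoints are distinct, are not conjugate along it, and are not visited by its interior.
\end{definition}

An admissible segment $e=\gamma|_{[0,T]}$ moves smoothly with its endpoints and remains admissible under small motions. Its length is a smooth function~$\ell_e$ of the endpoints, with
\begin{equation} \label{eq:first}
d\ell_e(X)=\langle X(\gamma(T)),\dot\gamma(T)\rangle-\langle X(\gamma(0)),\dot\gamma(0)\rangle .
\end{equation}
This expression vanishes for $X\in\g$.

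\begin{lemma} \label{lem:cut}
Let $\Omega\subseteq M$ be open. Every geodesic segment with endpoints in~$\Omega$ is a concatenation of admissible segments with endpoints in~$\Omega$.
\end{lemma}

\begin{proof}
If the segment lies on a closed geodesic, first cut it at points of~$\Omega$ into pieces shorter than the period. Thus, we can assume that the segment $\gamma|_{[0,T]}$ has finitely many multiple points. Cut it at a time~$t_1$ close to~$0$ and a time~$t_2$ close to~$T$ such that $\gamma(t_1)$ and~$\gamma(t_2)$ are simple points which are not conjugate.
\end{proof}

A vector field~$X$ is \emph{homothetic} if $\langle\nabla_uX,u\rangle$ takes the same value~$\lambda$ on all unit vectors~$u$.

\begin{lemma} \label{lem:omega}
There is a relatively compact open set $\Omega_0\neq\emptyset$ such that every homothetic field on a connected open set containing~$\Omega_0$ is the restriction of an element of~$\g$.
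\end{lemma}

\begin{proof}
A homothetic field is affine, so on a connected open set it is determined by its $1$-jet at a point~$o$. Exhaust~$M$ by relatively compact connected neighborhoods of~$o$. The spaces of $1$-jets at~$o$ of their homothetic fields decrease, so they stabilize at some term~$\Omega_0$. Every homothetic field~$X$ on~$\Omega_0$ then extends to~$M$. Along a geodesic, $\langle X,\dot\gamma\rangle$ has derivative~$\lambda$, so $\lambda=0$ by~\eqref{eq:rec}.
\end{proof}

\begin{definition}
A \emph{weighted graph}~$\Gamma$ has a finite set~$V$ of vertices placed in~$M$, and admissible edges~$e$ with real weights $\omega_e>0$. Distinct vertices may occupy the same point. Its length is $L=\sum\omega_e\ell_e$, which we regard as a function of the positions of the vertices. Its \emph{imbalance} is $b(\Gamma)=\sum_{v\in V}|\partial_vL|$. It is a \emph{weighted net} if $b(\Gamma)=0$. In this case, we denote by~$H$ the Hessian of~$L$ on~$T_V$, and by~$H_v$ its diagonal block at the vertex~$v$. We denote by~$\mu_\Gamma$ the weighted arclength measure of~$\Gamma$, lifted to~$SM$ and symmetrized under $u\mapsto -u$.
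\end{definition}

\begin{definition} \label{def:regular}
A weighted net is \emph{regular} if it is connected and
\begin{enumerate}
\item at every vertex~$v$, the directions of the edges span~$T_vM$, and $H_v$ is invertible; \label{r1}
\item the map $\g\to T_V$ is injective, and its image is both the kernel of~$H$ and the common kernel of the forms~$d\ell_e$; \label{r2}
\item there is a vertex at which no two edges have opposite directions, and through which no other part of the net passes. \label{r3}
\end{enumerate}
\end{definition}

\section{Recurrence and balance of forces} \label{sec:balance}

We show that forces applied in a bounded region can be balanced by geodesic segments under tension, with the help of a fixed finite set of vertices.

\medskip

Fix a relatively compact connected open set $\Omega\supseteq\Omega_0$. Call a geodesic segment \emph{short} if it lies in the $1$-neighborhood of~$\Omega$ and its length is less than~$r$. Here, $r\in(0,\frac12)$ is so small that short segments are uniquely minimizing and have no conjugate points, and that the Hessian of their length with respect to one endpoint is positive definite on the orthogonal complement of the segment. If $y$ and~$a$ are the ends of a short segment, $u_a(y)\in T_yM$ denotes the unit vector pointing to~$a$.

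A point $a\in M$ is \emph{tied} if there are two admissible segments from~$a$ to points of~$\Omega$ with opposite initial directions.

\begin{lemma} \label{lem:tied}
Tied points are dense in~$M$.
\end{lemma}

\begin{proof}
Let $U\subseteq M$ be a nonempty open set. For some~$T_0$, the set~$O$ of unit vectors over~$U$ whose geodesic meets~$\Omega$ at a time in~$(0,T_0)$ is open and nonempty. Apply~\eqref{eq:rec} to~$O$ with $t>T_0$. We obtain a segment with endpoints in~$\Omega$ which meets~$U$. By Lemma~\ref{lem:cut}, we can take it admissible. All but finitely many of its points are simple and conjugate to neither endpoint, and these points are tied.
\end{proof}

By Lemma~\ref{lem:tied} and the compactness of~$\overline\Omega$, there is a finite set~$A_0$ of tied points, at distance less than~$r/2$ from~$\Omega$, with the following property. For every $y\in\overline\Omega$, the vectors $u_a(y)$ with $a\in A_0$ and $0<d(y,a)<r/2$ positively span~$T_yM$. By compactness again, there is a constant~$C_0$ such that every $\xi\in T_yM$ can be written in terms of these vectors as
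\begin{equation} \label{eq:span}
\xi=\sum c_a\,u_a(y),\qquad c_a\geq 0,\qquad \sum c_a\leq C_0\,|\xi| .
\end{equation}
Fix a countable dense set $D=\{z_1,z_2,\dots\}\subseteq\Omega$ containing $A_0\cap\Omega$, and let $A_j=A_0\cup\{z_1,\dots,z_j\}$.

A vector field~$X$ defined on a subset $A\subseteq M$ is \emph{expanding} if $d\ell_e(X)\geq 0$ for every admissible segment~$e$ with endpoints in~$A$.

\begin{lemma} \label{lem:expanding}
Every bounded expanding field~$X$ on $A_0\cup D$ is the restriction of an element of~$\g$.
\end{lemma}

\begin{proof}
For a unit vector~$v$ over~$\Omega$, let $f^+(v)$ and~$f^-(v)$ be the upper and lower limits of $\langle X,v'\rangle$ as $v'$ tends to~$v$ among the unit vectors over~$D$, the value $v'=v$ being allowed. The function~$f^+$ is upper semicontinuous, $f^-$ is lower semicontinuous, and $f^-\leq f^+$.

Suppose that $v$ and $w=\varphi^sv$ lie over~$\Omega$, with $s>0$. Then
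\begin{equation} \label{eq:mono}
f^+(v)\leq f^-(w).
\end{equation}
Indeed, if the segment from~$v$ to~$w$ is admissible, we move its endpoints independently to nearby points of~$D$ and use~\eqref{eq:first}. The general case follows from Lemma~\ref{lem:cut}.

By~\eqref{eq:rec}, there are $v_i\to v$ and $t_i\to\infty$ with $\varphi^{t_i}v_i\to v$. Applying~\eqref{eq:mono} between the times~$s$ and~$t_i$, we get $f^-(\varphi^sv_i)\leq f^+(\varphi^{t_i}v_i)$. By semicontinuity, $f^-(w)\leq f^+(v)$. So equality holds in~\eqref{eq:mono}. For small $s>0$, this gives
\[
f^-(v)=f^+(\varphi^{-s}v)=f^-(\varphi^sv)=f^+(v).
\]
Therefore, $X|_D$ extends to a continuous field on~$\Omega$ such that $\langle X,\dot\gamma\rangle$ is constant along geodesics. This field is smooth, since near any point it is determined by its inner products with the directions to $n$ fixed nearby points. Hence it is a Killing field. By Lemma~\ref{lem:omega}, after subtracting an element of~$\g$, we can assume that $X=0$ on~$D$.

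Let $a\in A_0$, and let $\pm u$ be the initial directions of two segments which tie~$a$. Move their other endpoints to points of~$D$. Since the endpoints are not conjugate, we obtain $\langle X(a),u'\rangle\leq 0$ for a dense set of directions~$u'$ near~$u$ and near~$-u$. Thus, $X(a)=0$.
\end{proof}

\begin{proposition} \label{prop:balance}
There exist an integer~$j_1$, a finite set~$E_1$ of admissible segments with endpoints in~$A_{j_1}$ and a constant~$C_1$ with the following property. Let $A$ be a finite set with $A_{j_1}\subseteq A\subseteq A_0\cup\Omega$. Let $E(A)$ consist of~$E_1$ and of all the short segments with endpoints in~$A$. Then every $\alpha\in T_A^*$ vanishing on~$\g|_A$ can be written as
\[
\alpha=\sum_{e\in E(A)}c_e\,d\ell_e,\qquad c_e\geq 0,\qquad \sum c_e\leq C_1\sum_{a\in A}|\alpha_a| .
\]
\end{proposition}

\begin{proof}
Let $X$ be expanding on~$A_j$ and let $z\in A_j\cap\Omega$. We have $\langle X(z),u_a(z)\rangle\leq|X(a)|$ for the points~$a$ occurring in~\eqref{eq:span}. Taking $\xi=X(z)$ there, we obtain
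\begin{equation} \label{eq:bound}
|X(z)|\leq C_0\max_{A_0}|X| .
\end{equation}
In particular, if $X$ agrees with a Killing field on~$A_0$, it does so on~$A_j$.

Suppose that every~$A_j$ carries an expanding field $X_j\notin\g|_{A_j}$. After subtracting a Killing field and rescaling, $X_j|_{A_0}$ is a unit vector orthogonal to~$\g|_{A_0}$. By~\eqref{eq:bound}, a subsequence converges pointwise to a bounded expanding field on $A_0\cup D$ with the same normalization. This contradicts Lemma~\ref{lem:expanding}.

So for some~$j_1$, the expanding fields on~$A_{j_1}$ form the subspace~$\g|_{A_{j_1}}$. By duality, the convex cone generated by the forms~$d\ell_e$ is dense in the annihilator of this subspace. A dense convex subset of a finite-dimensional vector space is the whole space. Hence the cone equals the annihilator, and it is generated by a finite set~$E_1$ of segments. This proves the statement for $A=A_{j_1}$.

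In general, use~\eqref{eq:span} to match the component of~$\alpha$ at every point of $A\setminus A_{j_1}$ with short segments to~$A_0$. The remainder is supported on~$A_{j_1}$, vanishes on~$\g$, and its norm is bounded by a constant multiple of $\sum|\alpha_a|$.
\end{proof}

\section{Stars and second variation} \label{sec:stars}

We construct positive semidefinite forms which can be added to the second variation of a weighted net, and we determine their common kernel.

\medskip

Let $A$ be a finite set with $A_0\subseteq A\subseteq A_0\cup\Omega$.

\begin{definition}
A \emph{star} centered at $y\in\Omega$ is a family $\omega=(\omega_a)$ of nonnegative weights, indexed by the points $a\in A$ with $0<d(y,a)<r$, such that $\sum\omega_au_a(y)=0$ and the vectors~$u_a(y)$ with $\omega_a>0$ span~$T_yM$. We regard it as a weighted graph with a new vertex at~$y$, joined to the points~$a$ by short segments.
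\end{definition}

Let $h_\omega(X,\xi)$, where $X\in T_A$ and $\xi\in T_yM$, be the Riemannian Hessian of $\sum\omega_a\,d(y,a)$, seen as a quadratic form. It depends linearly on~$\omega$, and $h_\omega(0,\cdot)$ is positive definite. Define
\[
q_\omega(X)=\min_\xi h_\omega(X,\xi).
\]
The minimum is attained at a unique vector~$\xi_\omega(X)$. Since the gradient of $d(\cdot,a)$ is~$-u_a$, this vector is characterized by
\begin{equation} \label{eq:center}
\sum\omega_a\,\delta u_a(X,\xi)=0,
\end{equation}
where $\delta u_a(X,\xi)$ is the covariant derivative of~$u_a(y)$ when $y$ and~$a$ move with velocities~$\xi$ and~$X(a)$. Explicitly, $\delta u_a(X,\xi)=J'(0)$, where $J$ is the normal Jacobi field along the segment from~$y$ to~$a$ with boundary values $\xi^\perp$ and~$X(a)^\perp$.

For two stars $\omega$ and~$\omega'$ with the same center, the form
\begin{equation} \label{eq:Q}
Q_{\omega,\omega'}=q_{\omega+\omega'}-q_\omega-q_{\omega'}
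\end{equation}
is positive semidefinite, as the minimum of a sum is at least the sum of the minima. It vanishes at~$X$ if and only if $\xi_\omega(X)=\xi_{\omega'}(X)$. Let $K(A)\subseteq T_A$ be the common kernel of all these forms, for all centers. It contains~$\g|_A$, since $\xi_\omega(X)=X(y)$ for a Killing field~$X$.

\begin{proposition} \label{prop:stars}
There exists an integer~$j_2$ such that $K(A)=\g|_A$ for every finite set~$A$ with $A_{j_2}\subseteq A\subseteq A_0\cup\Omega$.
\end{proposition}

\begin{proof}
Let $X\in K(A)$, and let $\xi(y)$ be the common value of the vectors~$\xi_\omega(X)$ over the stars centered at~$y$. Locally, we can choose a star supported on~$A_0$ depending smoothly on its center. So $\xi$ is a smooth vector field on~$\Omega$, which depends only on~$X|_{A_0}$.

Since the vectors $u_a(y)$ positively span~$T_yM$, there is a star all of whose weights are positive. Hence the stars centered at~$y$ span the space of all linear relations among the~$u_a(y)$. By~\eqref{eq:center}, there is an endomorphism~$B_y$ of~$T_yM$ such that
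\begin{equation} \label{eq:B}
\delta u_a(X,\xi(y))=B_y\,u_a(y)\qquad\text{for all } a\in A \text{ with } 0<d(y,a)<r .
\end{equation}
It also depends only on~$X|_{A_0}$, and smoothly on~$y$.

Let $a\in A\cap\Omega$, and let $y$ tend to~$a$ along a geodesic. The right-hand side of~\eqref{eq:B} remains bounded. Hence the component of $X(a)-\xi(a)$ normal to this geodesic vanishes. As the geodesic is arbitrary and $n\geq 2$, we get
\begin{equation} \label{eq:agree}
X=\xi\quad\text{on } A\cap\Omega .
\end{equation}
Thus, $X$ is determined by~$X|_{A_0}$.

The spaces $K(A_j)|_{A_0}$ decrease with~$j$, so they stabilize at some index~$j_2$. Suppose that $A\supseteq A_{j_2}$. Then $X|_{A_0}$ extends to an element of~$K(A_j)$ for every~$j$, with the same $\xi$ and~$B$. By~\eqref{eq:B} and~\eqref{eq:agree}, for every $y\in\Omega$ and every $a\in D$ close to~$y$, the normal Jacobi field with boundary values $\xi(y)^\perp$ and~$\xi(a)^\perp$ has initial derivative~$B_yu_a(y)$. By continuity, this holds for every~$a\neq y$ close to~$y$. It follows that $B_yu\perp u$ for every unit vector~$u$, so $B_y$ is skew-symmetric. It also follows that, along the geodesic with initial vector~$u$ and for small times, $\xi^\perp$ is a Jacobi field with initial derivative~$B_yu$. Differentiating once and twice, we obtain
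\begin{equation} \label{eq:weyl}
(\nabla_u\xi)^\perp=B_yu,\qquad \big(\nabla^2_{u,u}\xi+R(\xi,u)u\big)^\perp=0 .
\end{equation}

We conclude with Weyl's observation that a conformal projective field is homothetic. By the first equation, every vector is an eigenvector of $\nabla\xi-B_y$. So $\nabla\xi=B_y+\lambda(y)\,{\rm Id}$, and $\xi$ is conformal. For a conformal field,
\[
\nabla^2_{u,u}\xi+R(\xi,u)u=(\mathcal L_\xi\nabla)(u,u)=2\,d\lambda(u)\,u-\nabla\lambda .
\]
By the second equation, $\nabla\lambda$ is proportional to every~$u$, so $\lambda$ is constant. By Lemma~\ref{lem:omega}, after subtracting an element of~$\g$ from~$X$, we can assume that $\xi=0$. Then $B=0$, and $X=0$ on $A\cap\Omega$. For $a\in A_0$, the relation~\eqref{eq:B} shows that $X(a)$ is tangent to every short segment from~$a$ to a point of~$\Omega$. Hence $X(a)=0$.
\end{proof}

\section{Closing up weighted graphs} \label{sec:closing}

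We combine the two previous sections to complete any weighted graph into a regular net, at a cost which does not depend on its length. We then make the weights integral.

\begin{theorem} \label{theo:closing}
There is a constant $C=C(\Omega)$ with the following property. For every weighted graph~$\Gamma$ with vertices in~$\Omega$ and every $\varepsilon>0$, there exists a regular weighted net~$G$ such that
\[
\mu_G\geq\mu_\Gamma\qquad\text{and}\qquad \length(G)\leq\length(\Gamma)+C\,b(\Gamma)+\varepsilon .
\]
\end{theorem}

\begin{proof}
Identify the vertices of~$\Gamma$ which occupy the same point. This does not increase~$b(\Gamma)$. Let $A'$ be the union of $A_{\max(j_1,j_2)}$ and of the vertex set of~$\Gamma$. Apply Proposition~\ref{prop:balance} to minus the differential of the length of~$\Gamma$. We obtain a weighted net~$G_0$ containing~$\Gamma$, with vertices in~$A'$ and of length at most $\length(\Gamma)+C\,b(\Gamma)$.

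For every $a\in A'$, choose $n$ short segments $[a,b_i]$ with independent initial directions, and an interior point~$c_i$ on each of them, with $b_i,c_i\in\Omega\setminus A'$. Let $A$ be the union of~$A'$ and of all these points. The short segments with endpoints in~$A$ form a connected graph. Indeed, $\Omega$ is connected, and the points of~$A_0$ at distance less than~$r/2$ from a given point of~$\Omega$ form a nonempty set and are pairwise joined by short segments.

By Proposition~\ref{prop:stars}, there are finitely many pairs of stars $(\omega_k,\omega_k')$ such that
\[
Q=\sum_kQ_{\omega_k,\omega_k'}
\]
has kernel~$\g|_A$. Choose one more star~$\omega_*$, with arms shorter than~$r/2$, whose center lies on no edge of~$G_0$, of~$E(A)$, or of the other stars. No two of its arms are opposite, since otherwise its center would lie on a segment of~$E(A)$.

For $t\in(0,1)$, consider the stars
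\[
(1-t)\,\omega_k,\qquad (1-t)\,\omega_k',\qquad t\,(\omega_k+\omega_k'),\qquad \omega_*,
\]
each with its own central vertex. They are balanced at their centers. The differential of their total length on~$T_A$ does not depend on~$t$, and it vanishes on~$\g|_A$. By Proposition~\ref{prop:balance}, we can cancel it with weights on~$E(A)$ which do not depend on~$t$. These weights can be taken all positive, since the same proposition applied to $-\sum_{E(A)}d\ell_e$ gives a relation with positive coefficients. We obtain a weighted net~$G_t$.

Finally, the signed combination
\[
\Sigma=\sum_{a\in A'}\sum_{i=1}^n\big([a,c_i]+[c_i,b_i]-[a,b_i]\big)
\]
of segments of~$E(A)$ is balanced at every vertex. For small $\eta,s>0$,
\[
G=G_0+\eta\,(G_t+s\Sigma)
\]
is a connected weighted net which satisfies the required inequalities and Definition~\ref{def:regular}.\eqref{r3}. We fix~$\eta$, and choose $s$ and then~$t$.

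At every vertex, the directions of the edges span the tangent space. The vertices not in~$A'$ are incident only to short edges, so their blocks~$H_v$ are positive definite. For $a\in A'$, the block~$H_a$ is independent of~$t$ and affine in~$s$, with slope
\[
\eta\sum_i{\rm Hess}_a\big(d(\cdot,c_i)-d(\cdot,b_i)\big).
\]
The $i$-th term is positive semidefinite by the triangle inequality. Its kernel is the direction of~$[a,b_i]$, because $b_i$ and~$c_i$ are not conjugate. So the slope is positive definite, and all the blocks are invertible except for finitely many values of~$s$. This gives~\eqref{r1}.

A Killing field vanishing on~$A_0$ vanishes on~$D$ by~\eqref{eq:bound}, so it is zero. A field annihilated by all the~$d\ell_e$ agrees with a Killing field on~$A$ by Proposition~\ref{prop:balance}, and then also at the centers of the stars, whose arms span.

It remains to compute the kernel of~$H$. Eliminate the displacements of the centers, on which $H$ is positive definite. By~\eqref{eq:Q}, the resulting form on~$T_A$ is $H'+t\eta Q$, where $H'$ does not depend on~$t$. Its kernel is isomorphic to that of~$H$. It contains~$\g|_A$, since $G$ is a critical point of a function invariant under isometries. On a complement of~$\g|_A$, the form~$Q$ is positive definite, so $\det(H'+t\eta Q)$ is a nonzero polynomial in~$t$. Thus, \eqref{r2} holds except for finitely many values of~$t$.
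\end{proof}

\begin{proposition} \label{prop:integer}
Let $G$ be a regular weighted net. There exist connected geodesic nets~$N_j$, which are not unions of closed geodesics, and numbers $\lambda_j>0$ such that $\lambda_j\,\mu_{N_j}$ converges weakly to~$\mu_G$.
\end{proposition}

\begin{proof}
Use normal coordinates around each vertex, and let $\mathcal S\subseteq T_V$ be the orthogonal complement of~$\g|_V$. The Hessian of~$L|_{\mathcal S}$ at the origin is nondegenerate. By the implicit function theorem, for rational weights close to those of~$G$, the restriction of the weighted length to~$\mathcal S$ has a critical point~$x$ close to the origin. The full gradient at~$x$ has the form~$K|_V$ with $K\in\g$. By invariance under isometries, it is orthogonal to~$K$ evaluated at the configuration~$x$. As $\g\to T_V$ is injective and $x$ is small, $K=0$. So $x$ is a weighted net, and we clear the denominators. The property~\eqref{r3} persists, so the image is not a union of closed geodesics.
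\end{proof}

\section{Nets of multiplicity one} \label{sec:one}

We now remove the multiplicities when $n\geq 3$. We will use the rounding lemma of Beck and Fiala~\cite{BF} in the following form.

\begin{lemma} \label{lem:BF}
Let $\mathsf A$ be a real matrix whose columns have $\ell^1$-norm at most~$\tau$. For every $w\in[0,1]^N$, there exists $\chi\in\{0,1\}^N$, which agrees with~$w$ at its integer coordinates, such that $\|\mathsf A(\chi-w)\|_\infty\leq\tau$.
\end{lemma}

\begin{proof}
Call a row active if its entries in the columns of the noninteger coordinates have $\ell^1$-norm greater than~$\tau$. There are fewer active rows than noninteger coordinates. So we can move these coordinates, keeping the values of the active rows fixed, until one of them becomes an integer, and repeat. The value of a row changes only after it has become inactive, hence by at most~$\tau$.
\end{proof}

\begin{theorem} \label{theo:one}
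Suppose that $n\geq 3$. Then the nets in Proposition~\ref{prop:integer} can be taken of multiplicity one. Furthermore, there exist $c,C>0$ such that, for every large integer~$m$, there are at least $e^{cm^2}$ connected geodesic nets of multiplicity one and length at most~$Cm^2$ with distinct images.
\end{theorem}

\begin{proof}
Merge the edges of~$G$ which have the same vertices and follow the same segment, and rescale the weights so that $0<\omega_e<1$. Use normal coordinates around each vertex. Let $\delta>0$ be small and let $m$ be large in terms of~$\delta$. The constants in $O(\cdot)$ depend only on~$G$, and those in $O_\delta(\cdot)$ may also depend on~$\delta$. The notation $o(1)$ refers to $m\to\infty$ with $\delta$ fixed.

\medskip

{\it Step 1. The clouds.}
For every $v\in V$, choose $2m$ independent uniform random points in the ball of radius~$\delta$ around~$v$. A \emph{triple} $(e,p,q)$ consists of an edge $e=vv'$ and of points $p$ and~$q$ chosen for~$v$ and~$v'$. It determines an admissible segment from~$p$ to~$q$ close to~$e$. The triple is \emph{bad} if this segment passes within~$m^{-3/4}$ of a chosen point other than $p$ and~$q$, and \emph{good} otherwise. Since $n\geq 3$, a triple is bad with probability
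\[
O_\delta\big(m\cdot m^{-\frac34(n-1)}\big)=O_\delta(m^{-1/2}).
\]
Fix a choice with $O_\delta(m^{3/2})$ bad triples. Only $O_\delta(m^{3/4})$ points belong to more than $m^{3/4}$ bad triples. For every~$v$, keep a set~$P_v$ of $m$ other points, and let $P=\bigsqcup P_v$. From now on, triples have their points in~$P$. Choose $S_v\subseteq P_v$ with $\lceil\delta m\rceil$ elements. A good triple is \emph{reserved} if one of its points lies in $S=\bigsqcup S_v$.

For a real function~$w$ on the good triples, extended by zero to the bad ones, let
\[
L_w(x)=\frac1m\sum w(e,p,q)\,\ell_e(x_p,x_q),
\]
where $x_p$ is the position of the vertex~$p$. Let $F(w)\in(\R^n)^P$ be the gradient of~$L_w$ at the configuration $x_p=p$. It is \emph{compatible}, in the sense that it is orthogonal to the Killing fields evaluated on~$P$.

\begin{claim} \label{claim:inverse}
Every compatible vector~$F$ equals~$F(w)$ for some~$w$ with $\|w\|_\infty=O(\|F\|_\infty)$. It also equals~$F(w)$ for some~$w$ supported on the reserved triples, with $\|w\|_\infty=O_\delta(\|F\|_\infty)$.
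\end{claim}

\begin{proof}
Normalize $\|F\|_\infty=1$. For $p\in P_v$, write $F_p=\bar F_v+F_p^\circ$, where $\bar F_v$ is the mean of~$F$ over~$P_v$. The vector~$\bar F$ is within~$O(\delta)$ of the orthogonal complement of~$\g|_V$. By Definition~\ref{def:regular}.\eqref{r2}, there are numbers $\gamma_e=O(1)$ with $\sum\gamma_e\nabla\ell_e=\bar F+O(\delta)$. By~\eqref{r1}, there are linear forms~$\lambda_{v,e}$ such that $\sum_e\lambda_{v,e}(f)\,\partial_v\ell_e=f$ for every $f\in T_vM$. On the good triples, let
\[
w(e,p,q)=\gamma_e+\lambda_{v,e}(F_p^\circ)+\lambda_{v',e}(F_q^\circ).
\]
As $F^\circ$ has mean zero on each cloud, $F(w)=F+O(\delta)$. The error is compatible, so we obtain the first assertion by iteration.

For the second one, let $p\in P_v\setminus S_v$. The sum of $\frac1m\partial_p\ell_e$ over the reserved triples $(e,p,q)$ equals $\delta\,(\partial_v\ell_e+O(\delta))$, and these vectors span~$\R^n$ as $e$ varies. So we can match~$F_p$ using weights~$O_\delta(1)$ on the reserved triples containing~$p$. The remainder is compatible and supported on~$S$, and we apply the first assertion to the clouds~$S_v$.
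\end{proof}

{\it Step 2. The graph.}
Start with the weight~$\omega_e$ on every good triple $(e,p,q)$. Since $G$ is balanced, the gradient is~$O(\delta)$. By Claim~\ref{claim:inverse}, there are weights $w^1=\omega_e+O(\delta)$ with $F(w^1)=0$.

On the good triples which are not reserved, replace~$w^1$ with independent $\{0,1\}$-valued random variables of mean~$w^1$. With probability tending to~$1$, the following holds. First, the gradient and the normalized degrees $\frac1m\sum_qw(e,p,q)$ change uniformly by~$o(1)$, by Hoeffding's inequality. Second, for every~$e$, the $m\times m$ matrix~$Z$ of the changes has operator norm~$o(m)$, since ${\mathbb E}\,{\rm tr}\,(ZZ^T)^2\leq 2m^3$.

Fix such an outcome. By Claim~\ref{claim:inverse}, we restore $F=0$ by changing the reserved weights by~$o(1)$. They remain in~$(0,1)$. Now, apply Lemma~\ref{lem:BF}, with one row for every coordinate of~$mF(w)$ and one for every degree $\sum_qw(e,p,q)$. The columns have $\ell^1$-norm~$O(1)$. We obtain a $\{0,1\}$-valued function~$\chi$, supported on the good triples, such that
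\begin{equation} \label{eq:chi}
\|F(\chi)\|_\infty=O(\tfrac1m),\quad
\tfrac1m\textstyle\sum_q\chi(e,p,q)=\omega_e+O(\delta),\quad
\tfrac1m\|\chi_e-\omega_e\mathbf 1\|_{\rm op}=O(\sqrt\delta).
\end{equation}
Here, $\chi_e$ is the matrix $(\chi(e,p,q))_{p,q}$, the matrix~$\mathbf 1$ has all its entries equal to~$1$, and the degree estimate holds at both ends of~$e$. For the last estimate, the $O(\delta m^2)$ reserved or bad entries are bounded in Hilbert--Schmidt norm.

The bipartite graph defined by~$\chi_e$ is connected. Indeed, by~\eqref{eq:chi}, there is an edge between the sets of neighbors of any $p\in P_v$ and $q\in P_{v'}$. So the graph defined by~$\chi$ is connected.

\medskip

{\it Step 3. The positions.}
Let $\mathbf H$ be the Hessian of~$L_\chi$ at the configuration~$P$, and let $\|\xi\|_2^2=\frac1m\sum_p|\xi_p|^2$. By~\eqref{eq:chi}, in the corresponding operator norm, $\mathbf H$ is within $O(\sqrt\delta)$ of the operator
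\[
(\mathbf H_0\,\xi)_p=H_v\,\xi_p+\sum_{e=vv'}\omega_e\,\partial^2_{vv'}\ell_e\;\bar\xi_{v'},\qquad p\in P_v,
\]
where $\bar\xi_{v'}$ is the mean of~$\xi$ over~$P_{v'}$. This operator acts as~$H$ on the fields which are constant on each cloud, and as~$H_v$ on the fields of mean zero on~$P_v$. By regularity, its kernel~$\mathcal K$ consists of the elements of~$\g|_V$, extended as constants on the clouds. Moreover, its inverse on $\mathcal S=\mathcal K^\perp$ has norm~$O(1)$. Let $\Pi$ be the orthogonal projection onto~$\mathcal S$. For small~$\delta$, the operator~$\Pi\mathbf H$ is invertible on~$\mathcal S$, with inverse of norm~$O(1)$.

The same is true in the sup norm. Indeed, let $\Pi\mathbf H\xi=f$ with $\xi\in\mathcal S$, so that $\|\xi\|_2=O(\|f\|_\infty)$. The $\mathcal K$-component of~$\mathbf H\xi$ and the contribution of the off-diagonal blocks to~$(\mathbf H\xi)_p$ are pointwise~$O(\|\xi\|_2)$. The diagonal block at~$p$ is $H_v+O(\delta)$, which has a bounded inverse. Hence $|\xi_p|=O(\|f\|_\infty)$.

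Consider the map $\xi\mapsto\Pi\nabla L_\chi(P+\xi)$ from a neighborhood of the origin in~$\mathcal S$ to~$\mathcal S$, in the sup norm. Its value at the origin is~$O(\frac1m)$, the inverse of its derivative at the origin is~$O(1)$, and its second derivative is~$O(1)$. By the contraction principle, it vanishes at some~$\xi$ with $\|\xi\|_\infty=O(\frac1m)$. The full gradient at $P+\xi$ is the constant extension of~$K|_V$ for some $K\in\g$. It is orthogonal to~$K$ evaluated at~$P+\xi$, which differs from it by $O(\delta\,|K|_V|)$. So $K=0$. Therefore, $P+\xi$ and~$\chi$ define a geodesic net~$N(\chi)$, all of whose edges have weight one.

\medskip

{\it Step 4. Conclusion.}
The vertices and the edges have moved by~$O(\frac1m)$, which is much less than~$m^{-3/4}$. Since we use only good triples and admissible segments, distinct vertices of~$N(\chi)$ occupy distinct points, and the interior of an edge contains no vertex. So no edge overlaps itself, and two edges sharing an arc have the same endpoints and coincide. For small~$\delta$, they then come from the same triple. Thus, $N(\chi)$ has multiplicity one. At the points of the cloud of the vertex given by~\eqref{r3}, no two edges are opposite. So $N(\chi)$ is not a union of closed geodesics. By~\eqref{eq:chi}, the measures $m^{-2}\mu_{N(\chi)}$ converge weakly to~$\mu_G$ as $\delta\to 0$ and $m\to\infty$. This proves the first assertion.

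Now, fix~$\delta$. The length of~$N(\chi)$ is~$O(m^2)$. In Step~2, there are at least $m^2/2$ random variables, whose means are bounded away from $0$ and~$1$. So each outcome has probability at most~$e^{-2cm^2}$ for some $c>0$, and there are at least $e^{cm^2}$ successful outcomes. They give distinct functions~$\chi$.

Suppose that $N(\chi)$ and~$N(\chi')$ have the same image. Let $\sigma$ be the edge of~$N(\chi)$ given by a triple $(e,p,q)$. Some edge~$\sigma'$ of~$N(\chi')$ shares an arc with the middle third of~$\sigma$. Extend this common arc as far as possible. Each of its ends is an end of~$\sigma$ or of~$\sigma'$, so it lies within~$O(\frac1m)$ of a point of~$P$. Since both triples are good, this point belongs to both. By admissibility, an edge approaches one of its own vertices only near the corresponding end. Hence $\sigma$ and~$\sigma'$ coincide up to arcs of length~$O(\frac1m)$, and they come from the same triple. By symmetry, $\chi=\chi'$.
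\end{proof}

\section{Density and equidistribution}

We deduce the results stated in the introduction.

\begin{proof}[Proof of Theorems~\ref{theo:A} and~\ref{theo:C}]
Let $U\subseteq M$ be a small open ball. Choose $\Omega$ containing~$U$, and apply Theorem~\ref{theo:closing} to an admissible segment in~$U$. We obtain a regular weighted net meeting~$U$. By Proposition~\ref{prop:integer}, or Theorem~\ref{theo:one} if $n\geq 3$, a geodesic net with the required properties meets~$U$. So these nets are dense, and in particular they have infinitely many distinct images. Theorem~\ref{theo:C} follows from the second assertion of Theorem~\ref{theo:one}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:B}]
Fix $\varepsilon\in(0,\frac14)$ and even continuous functions $f_1,\dots,f_k$ on~$SM$ with $|f_i|\leq 1$. Choose~$\Omega$ so large that the unit vectors over~$\Omega$ have measure at least $1-\varepsilon$. Let $C$ be the constant of Theorem~\ref{theo:closing} and let $T>2C/\varepsilon$. The set~$Y$ of vectors~$v$ such that $v$ and~$\varphi^Tv$ both lie over~$\Omega$ has measure at least $1-2\varepsilon$. By the invariance of~$\mu$,
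\[
\left|\frac1{\mu(Y)}\int_Y\frac1T\int_0^Tf_i(\varphi^tv)\,dt\,d\mu(v)-\int_{SM}f_i\,d\mu\right|\leq 4\varepsilon .
\]
Approximate the average over~$Y$ within~$\varepsilon$, simultaneously for all~$i$, by a finite convex combination with coefficients $c_l>0$ at vectors $v_l\in Y$. Let $\Gamma$ consist of the segments of length~$T$ with initial vectors~$v_l$ and weights~$c_l/T$, subdivided according to Lemma~\ref{lem:cut}. It has length~$1$, and $b(\Gamma)\leq 2/T$ since the subdivision points are balanced.

Theorem~\ref{theo:closing} provides a regular weighted net~$G$ such that $\mu_G-\mu_\Gamma$ is a nonnegative measure of mass at most~$2\varepsilon$. By Proposition~\ref{prop:integer}, or Theorem~\ref{theo:one} if $n\geq 3$, there is a connected geodesic net, of multiplicity one in the latter case, on which the average of every~$f_i$ is within $10\varepsilon$ of~$\int f_i\,d\mu$. Since the weak topology on probability measures on~$SM$ is metrizable, the theorem follows.
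\end{proof}

\begin{thebibliography}{CLNR}

\bibitem[Ba]{B} V.~Bangert, \emph{Closed geodesics on complete surfaces}, Math. Ann. 251 (1980).

\bibitem[Be]{Be} I.~Beach, \emph{The shortest geodesic flower on a manifold with locally convex ends and finite volume}, arXiv:2605.12642.

\bibitem[BF]{BF} J.~Beck and T.~Fiala, \emph{``Integer-making'' theorems}, Discrete Appl. Math. 3 (1981).

\bibitem[BM]{BM} K.~Burns and V.~Matveev, \emph{Open problems and questions about geodesics}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem[CLNR]{CLNR} G.~Chambers, Y.~Liokumovich, A.~Nabutovsky and R.~Rotman, \emph{Geodesic nets on non-compact Riemannian manifolds}, J. Reine Angew. Math. 799 (2023).

\bibitem[Co]{C} R.~Connelly, \emph{Rigidity and energy}, Invent. Math. 66 (1982).

\bibitem[LiS]{LiS} X.~Li and B.~Staffa, \emph{On the equidistribution of closed geodesics and geodesic nets}, Trans. Amer. Math. Soc. 376 (2023).

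\bibitem[LS]{LS} Y.~Liokumovich and B.~Staffa, \emph{Generic density of geodesic nets}, Selecta Math. 30 (2024).

\bibitem[NP]{NP} A.~Nabutovsky and F.~Parsch, \emph{Geodesic nets: some examples and open problems}, Exp. Math. 32 (2023).

\bibitem[NR]{NR} A.~Nabutovsky and R.~Rotman, \emph{Volume, diameter and the minimal mass of a stationary $1$-cycle}, Geom. Funct. Anal. 14 (2004).

\bibitem[NRS]{NRS} A.~Nabutovsky, R.~Rotman and S.~Sabourau, \emph{Sweepouts of closed Riemannian manifolds}, arXiv:2007.14954.

\bibitem[O]{O} OpenAI, \emph{Infinitely many closed geodesic images on every Riemannian sphere}, preprint (2026), github.com/openai/math.

\bibitem[RW]{RW} B.~Roth and W.~Whiteley, \emph{Tensegrity frameworks}, Trans. Amer. Math. Soc. 265 (1981).

\bibitem[St]{S} B.~Staffa, \emph{Weyl law for $1$-cycles}, arXiv:2410.23192.

\bibitem[Th]{T} G.~Thorbergsson, \emph{Closed geodesics on non-compact Riemannian manifolds}, Math. Z. 159 (1978).

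\end{thebibliography}

\end{document}
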